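\documentclass{amsart}

\title{A Baumgartner--Hajnal theorem at the successor of a measurable cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\DeclareMathOperator{\ot}{ot}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\col}{col}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{theorem}{Theorem}

{\theoremstyle{definition}
  \newtheorem{remark}[definition]{Remark}
  \newtheorem*{notation}{Notation}
}

\begin{document}

\begin{abstract}
We prove that if $\kappa$ is a measurable limit of strongly compact cardinals, then $\kappa^+ \rightarrow (\alpha)^2_k$ for every $\alpha < \kappa^+$ and every finite $k$. The same conclusion holds with $\kappa^+$ replaced by any partial order $P$ such that $P \rightarrow (\kappa)^1_\kappa$.
\end{abstract}

\maketitle

\section{Introduction}

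The {\em ordinal partition relations} record how long a homogeneous set must exist for an arbitrary colouring of an ordered set. We will use them in the following form.

\begin{definition}
Let $P$ be a partial order, $\alpha$ an ordinal and $\mu$ a cardinal.
\begin{itemize}
\item $P \rightarrow (\alpha)^1_\mu$ means that every function from $P$ to $\mu$ is constant on some chain of order type $\alpha$.
\item $P \rightarrow (\alpha)^2_\mu$ means that every function from $\{ (x, y) : x <_P y \}$ to $\mu$ is constant on the pairs from some chain of order type $\alpha$. Such a chain is called {\em homogeneous}.
\end{itemize}
\end{definition}

For countable $\alpha$ and finitely many colours the theory is complete. Baumgartner and Hajnal \cite{BH} proved that $\omega_1 \rightarrow (\alpha)^2_k$ for all $\alpha < \omega_1$ and $k < \omega$, and Galvin \cite{Galvin} found a proof which avoids forcing. Todorcevic \cite{Todorcevic} confirmed a conjecture of Galvin by showing that $\omega_1$ can be replaced by any partial order $P$ with $P \rightarrow (\omega)^1_\omega$.

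Suppose now that $\kappa$ is regular and uncountable. Sierpi\'nski's colouring shows that $\kappa^+ \not\rightarrow (\kappa^+)^2_2$, and the Milner--Rado paradox \cite{MilnerRado} shows that $\kappa^+ \not\rightarrow (\kappa^\omega + 1)^2_\omega$. So the correct analogue of the Baumgartner--Hajnal theorem is
\[
\kappa^+ \rightarrow (\alpha)^2_k \quad \mbox{for all $\alpha < \kappa^+$ and $k < \omega$.} \tag{$*$}
\]
Questions about relations of this kind go back to Erd\H{o}s and Hajnal \cite{ErdosHajnal}; see \cite{HajnalLarson} for a survey. The main steps towards $(*)$ are these:
\begin{itemize}
\item (Baumgartner, Hajnal and Todorcevic \cite{BHT}) If $k < \omega$ and $2^{|\xi|} < \kappa$, then $(2^{<\kappa})^+ \rightarrow (\kappa + \xi)^2_k$.
\item (Brodsky \cite{Brodsky}) In that theorem $(2^{<\kappa})^+$ can be replaced by any tree which is not a union of $2^{<\kappa}$ antichains.
\item (Shelah \cite{Shelah761}) If $\theta < \kappa$ is strongly compact and $\xi, \mu < \theta$, then $(2^{<\kappa})^+ \rightarrow (\kappa + \xi)^2_\mu$.
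\item (Foreman and Hajnal \cite{ForemanHajnal}) If $\kappa^{<\kappa} = \kappa$ and $\kappa$ carries a $\kappa$-dense ideal, then $\kappa^+ \rightarrow (\kappa^2 + 1, \alpha)^2$ for all $\alpha < \kappa^+$.
\item (Foreman and Hajnal \cite{ForemanHajnal}) If $\kappa$ is measurable, then $\kappa^+ \rightarrow (\alpha)^2_k$ for all $k < \omega$ and $\alpha < \Omega$. Here $\Omega$ is a certain ordinal which is closed under the primitive recursive ordinal operations, but is less than $\kappa^+$.
\end{itemize}
The last result is the closest to ours. It leaves open whether the bound $\Omega$ can be removed, and as far as we know $(*)$ has not been shown to be consistent for any regular uncountable $\kappa$.

We show that $(*)$ is true whenever $\kappa$ is a measurable limit of strongly compact cardinals, so for example whenever $\kappa$ is extendible. We also prove the analogue of Todorcevic's theorem for these cardinals. The statements are Theorems \ref{mainthm} and \ref{mainthm2} in Section \ref{mainsection}. We do not decide whether measurability alone implies $(*)$.

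Our construction resembles the way in which Cummings and Morgan \cite{CummingsMorgan}, following Garti and Shelah \cite{GartiShelah}, obtain an ultrafilter on a cardinal which carries no measure. They glue together measures on consecutive intervals by an ultrafilter on the index set. They then arrange that the separate decisions made about a set on the various intervals are captured by a small amount of data. We iterate a similar gluing along well-founded trees with measure one branching, which are transfinite relatives of the fat trees of \cite{Merimovich, CummingsMorgan}. Two problems have to be solved:
\begin{itemize}
\item In \cite{CummingsMorgan} the local decisions are captured by a scale. We have to glue $\kappa$ many pieces, which may be increasingly complicated, and still have fewer than $\kappa$ possible outcomes. We use an ultrafilter on the set of all simplified pieces in place of the scale. It exists because the pieces can be simplified without loss of order type in the limit.
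\item Our homogeneous sets have size $\kappa$, so they can not be placed one after another inside a model of size $\kappa$. We work throughout with the trees of measures, and extract an actual homogeneous set only at the end.
\end{itemize}
The pigeonhole argument on sequences of colours and the use of an elementary submodel are adapted from \cite{BH, BHT}. No forcing is used.

The sections are arranged as follows:
\begin{itemize}
\item In Section \ref{gluesection}, we recall two facts about ultrafilters and use them to reduce the number of parts in a partition.
\item In Section \ref{motivationsection}, we describe the simplest case of the construction informally.
\item In Section \ref{plansection}, we define our trees of measures, which we call plans.
\item In Section \ref{realisesection}, we extract homogeneous chains from plans.
\item In Section \ref{reflectionsection}, we build plans by reflection.
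\item In Section \ref{mainsection}, we put the pieces together.
\end{itemize}

\begin{notation}
The following conventions are in force from now on.
\begin{itemize}
\item $\kappa$ is a measurable limit of strongly compact cardinals, and $0 < k < \omega$. A set is {\em small} if its cardinality is less than $\kappa$.
\item $P_\theta(I)$ is the set of subsets of $I$ of size less than $\theta$.
\item If $W$ is a countably complete ultrafilter, then $j_W$ is its ultrapower map into a transitive class, and $[f]_W$ is the set represented by $f$.
\item An ordinal is {\em indecomposable} if it is a power of $\omega$. When such an ordinal is partitioned into finitely many pieces, one piece has the full order type.
\end{itemize}
\end{notation}

\section{Gluing ultrafilters and reducing partitions} \label{gluesection}

We begin with two known facts, whose proofs are short enough to include. The first is due to Menas \cite{Menas}, and is itself an instance of gluing.

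\begin{lemma} \label{menas}
Every proper $\kappa$-complete filter extends to a $\kappa$-complete ultrafilter.
\end{lemma}

\begin{proof}
For each $\xi < \kappa$, use a strongly compact cardinal between $\xi$ and $\kappa$ to extend the filter to a $|\xi|^+$-complete ultrafilter $U_\xi$. Let $E$ be a non-principal $\kappa$-complete ultrafilter on $\kappa$. Then $\{ X : \{ \xi : X \in U_\xi \} \in E \}$ is as required.
\end{proof}

The second is a form of Kunen's lemma \cite{Kunen} that an ordinal is moved by only finitely many measurable cardinals. Related statements about ranks are studied by Shelah in \cite{Shelah938}.

\begin{definition}
Let $\theta < \kappa$ be an uncountable cardinal. An ordinal $\rho$ is {\em $\theta$-stable} if $j_W(\rho) = \rho$ for every $\theta$-complete ultrafilter $W$ on a small set.
\end{definition}

\begin{lemma} \label{kunen}
Every ordinal is $\theta$-stable for all sufficiently large $\theta < \kappa$.
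\end{lemma}

\begin{proof}
We argue by induction on the ordinal $\rho$. If $\rho$ is $\omega_1$-stable we are done. Otherwise there is a countably complete ultrafilter $W_0$ on some $\mu < \kappa$ with $j_{W_0}(\rho) > \rho$, and so $\rho = [f]_{W_0}$ for some $f : \mu \rightarrow \rho$. By induction and the inaccessibility of $\kappa$, there is $\theta < \kappa$ such that $\theta > 2^\mu$ and every value of $f$ is $\theta$-stable.

Let $W$ be a $\theta$-complete ultrafilter on a small set, with ultrapower $M$. Then $j_W(W_0) = W_0$ and $j_W(f) = f$. Since $M$ is closed under $\mu$-sequences, it computes correctly the order type of $\prod_{t < \mu} f(t)/W_0$. This order type is $\rho$, so $j_W(\rho) = \rho$ by elementarity.
\end{proof}

The next definition is a version of the good sets of \cite[Section 3]{BHT}, in which different colours may be given different lengths.

\begin{definition}
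A {\em pattern} is a finite sequence $\tau$ of pairs $(i, \gamma)$, where $i < k$ and $\gamma$ is a non-zero ordinal. The ordinals $\gamma$ are the {\em lengths} of $\tau$, and $\tau$ is {\em indecomposable} if all its lengths are. We write $\tau(i, \gamma)$ for $\tau^\frown \langle (i, \gamma) \rangle$.

Let $L$ be a well-ordered set whose pairs are coloured with colours less than $k$.
\begin{itemize}
\item A {\em copy} of the empty pattern is a one-element subset of $L$.
\item A {\em copy} of $\tau(i, \gamma)$ is a union $\bigcup_{\xi < \gamma} A_\xi$ of copies of $\tau$, such that whenever $\xi < \eta < \gamma$, $x \in A_\xi$ and $y \in A_\eta$, we have that $x < y$ and the pair $(x, y)$ has colour $i$.
\end{itemize}
\end{definition}

The following facts are immediate, the last one by induction on the number of entries in $\tau$:
\begin{itemize}
\item The copies of $\tau(i, 1)$ are the copies of $\tau$.
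\item A copy of $\tau(i, \gamma)$ contains a copy of $\tau(i, \beta)$ for $0 < \beta \le \gamma$. It also contains a set of order type $\gamma$ all of whose pairs have colour $i$.
\item If $\tau$ is indecomposable and a copy of $\tau$ is partitioned into finitely many pieces, then some piece contains a copy of $\tau$.
\end{itemize}

By the Milner--Rado paradox the last fact fails for countable partitions. Our substitute is that any small partition can be reduced to fewer than $\theta$ pieces, where $\theta$ does not depend on the size of the partition.

\begin{lemma} \label{reduce}
Let $\theta < \kappa$ be strongly compact, and suppose that $\rho$ and all the lengths of the pattern $\tau$ are $\theta$-stable. Let $i < k$, $0 < \gamma < \rho$ and $\mu < \kappa$. Then there is $\gamma'$ with $\gamma \le \gamma' < \rho$ such that every function from a copy of $\tau(i, \gamma')$ into $\mu$ takes fewer than $\theta$ values on some copy of $\tau(i, \gamma)$ contained in its domain.
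\end{lemma}

\begin{proof}
Call a pattern $\sigma$ {\em reducible} if every function from a copy of $\sigma$ into a small set takes fewer than $\theta$ values on some copy of $\sigma$ contained in its domain.

\begin{claim} \label{reduceclaim}
Let $\sigma$ be reducible and let $\theta \le \nu < \kappa$. There is a $\theta$-complete ultrafilter $W$ on a small set such that for all $l < k$ and $\beta > 0$, every function from a copy of $\sigma(l, j_W(\beta))$ into $\nu$ takes fewer than $\theta$ values on some copy of $\sigma(l, \beta)$ contained in its domain.
\end{claim}

\begin{proof}
Let $I = P_\theta(\nu)$, and let $W$ be a fine $\theta$-complete ultrafilter on $P_\theta(I)$. Let $d$ be a function into $\nu$ whose domain is a copy $\bigcup_{\xi < j_W(\beta)} A_\xi$ of $\sigma(l, j_W(\beta))$. For each $\xi$ choose a copy $A'_\xi \subseteq A_\xi$ of $\sigma$ with $d[A'_\xi] \in I$. For $b \in P_\theta(I)$ let
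\[
Z_b = \{ \xi < j_W(\beta) : d[A'_\xi] \in b \}.
\]
By fineness each $\xi < j_W(\beta)$ lies in $Z_b$ for $W$-almost all $b$. Hence the map
\[
\xi \longmapsto [\, b \mapsto \ot(Z_b \cap \xi) \,]_W
\]
is strictly increasing, and its values are less than $[\, b \mapsto \ot(Z_b) \,]_W$. It follows that $[\, b \mapsto \ot(Z_b) \,]_W \ge j_W(\beta)$, so $\ot(Z_b) \ge \beta$ for some $b$.

The set $\bigcup_{\xi \in Z_b} A'_\xi$ contains a copy of $\sigma(l, \beta)$. The values of $d$ on this set lie in $\bigcup b$, which has size less than $\theta$ because $\theta$ is regular.
\end{proof}

The empty pattern is reducible. By Claim \ref{reduceclaim}, if $\sigma$ is reducible and $\beta$ is $\theta$-stable then $\sigma(l, \beta)$ is reducible. So $\tau$ is reducible. Apply the claim once more with $\sigma = \tau$ and $\nu = \max(\theta, \mu)$, and let $\gamma' = j_W(\gamma)$. Then $\gamma \le \gamma' < j_W(\rho) = \rho$, as Lemma \ref{reduce} requires.
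\end{proof}

\section{Motivation for the construction} \label{motivationsection}

Nothing in this section is needed for the proofs.

Let $U$ be a measure on $\kappa$. Its $n$-fold product is a measure on the ordinal $\kappa^n$, all of whose members have order type $\kappa^n$. There is no such measure on $\kappa^\omega$. However $\kappa^\omega$ is a sum of intervals of types $\kappa^n$, and as in \cite[Section 2]{CummingsMorgan} we may glue the measures on these intervals by an ultrafilter on $\omega$.

The feature of this construction that matters for us is that the behaviour of a set is described by one bit for each interval. More precisely, let $F$ be the filter of sets which have measure one in every interval. Then there are only $2^{\aleph_0}$ sets modulo $F$. An elementary submodel $N$ of size $\kappa$ which contains $F$ therefore contains a representative of every class. So a partition coming from outside $N$ can be replaced by a partition inside $N$.

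This feature survives sums of fewer than $\kappa$ intervals. It is lost when we glue $\kappa$ many intervals by a measure and the number of classes on the intervals is unbounded in $\kappa$. A set then makes a separate choice on each interval, and there are too many sequences of choices. This is the same difficulty that a scale removes in \cite{CummingsMorgan}.

Our solution is to change the index set. An index will be a piece together with a partition of that piece into $\theta$ parts. By Lemma \ref{reduce}, for any small family of sets there are long pieces on which every set in the family is a union of parts. By Lemma \ref{menas} there is a $\kappa$-complete ultrafilter on the indices such that each set is a union of parts almost everywhere. After gluing by this ultrafilter, each set is described by a single subset of $\theta$. This is carried out in Lemma \ref{longsum}.

\section{Plans and trims} \label{plansection}

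Fix a partial order $P$ and a colouring $c$ of the pairs $x < y$ from $P$ with colours less than $k$. For $y \in P$ and $i < k$ let
\[
P_i(y) = \{ x \in P : x < y \mbox{ and } c(x, y) = i \}.
\]

\begin{definition}
A {\em plan} $p$ is a non-empty tree of finite sequences from $\kappa$ with no infinite branch, with the following additional structure. Each node $u$ is of exactly one of three kinds:
\begin{itemize}
\item A {\em leaf} has no successors. It is either {\em blank} or {\em labelled} by an element of $P$.
\item A {\em short} node has successors $u^\frown \langle \xi \rangle$ for $\xi < \epsilon$, where $0 < \epsilon < \kappa$.
\item A {\em long} node has successors $u^\frown \langle \xi \rangle$ for all $\xi < \kappa$, and carries a non-principal $\kappa$-complete ultrafilter $G_u$ on $\kappa$.
\end{itemize}
Every node $u$ which is not a leaf carries a colour $\col(u) < k$.
\end{definition}

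``Almost all successors of $u$'' means all of them if $u$ is short, and a $G_u$-large set of them if $u$ is long. In both cases this quantifier commutes with small conjunctions.

We write $p_u$ for the plan consisting of the part of $p$ at and above $u$, and we identify its nodes with the corresponding nodes of $p$. The {\em children} of $p$ are the plans $p_\xi = p_{\langle \xi \rangle}$. They have smaller rank than $p$, so we may use induction on plans. A plan with only one node is {\em trivial}. We identify $x \in P$ with the trivial plan labelled by $x$.

\begin{definition}
Let $p$ be a plan.
\begin{itemize}
\item A {\em trim} of $p$ is a subtree which contains the root, and contains almost all successors of each of its nodes that is not a leaf of $p$.
\item $F(p)$ is the set of $X \subseteq P$ such that for some trim, all labels in that trim belong to $X$.
\item Sets $X, Y \subseteq P$ are {\em $p$-equivalent} if $P \setminus (X \triangle Y) \in F(p)$. The plan $p$ is {\em narrow} if there are fewer than $\kappa$ classes for $p$-equivalence.
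\item For $X \subseteq P$, the plan $p|X$ is obtained from $p$ by making blank each leaf whose label is not in $X$.
\end{itemize}
\end{definition}

The intersection of a small family of trims is a trim, so $F(p)$ is a $\kappa$-complete filter, possibly improper. If $p$ is non-trivial, then $X \in F(p)$ if and only if $X \in F(p_\xi)$ for almost all $\xi$. Thus $F(p)$ is obtained by gluing the filters of the children.

The next relation says that one plan lies below another with colour $i$, in whatever order we descend through the two trees.

\begin{definition} \label{belowdef}
For $i < k$ we define $p \lhd_i q$ by recursion on pairs of plans.
\begin{itemize}
\item If $p$ and $q$ are both trivial, then $p \lhd_i q$ if and only if one of them is blank, or their labels $x$ and $y$ satisfy $x \in P_i(y)$.
\item Otherwise $p \lhd_i q$ if and only if both of the following hold:
\begin{itemize}
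\item If $p$ is non-trivial, then $p_\xi \lhd_i q$ for almost all $\xi$.
\item If $q$ is non-trivial, then $p \lhd_i q_\xi$ for almost all $\xi$.
\end{itemize}
\end{itemize}
A plan $p$ is {\em coherent} if the following hold for every node $u$ which is not a leaf, where $i = \col(u)$:
\begin{itemize}
\item If $u$ is short, then $p_{u^\frown \langle \xi \rangle} \lhd_i p_{u^\frown \langle \eta \rangle}$ for all successors with $\xi < \eta$.
\item If $u$ is long, then $p_{u^\frown \langle \xi \rangle} \lhd_i p_u$ for all $\xi < \kappa$.
\end{itemize}
\end{definition}

The last clause compares a plan with one of its own children. It expresses that each child lies below almost all the later ones.

\begin{lemma} \label{basic}
Let $p$ and $q$ be plans, let $i < k$, and let $X, Y \subseteq P$.
\begin{enumerate}
\item For $y \in P$, $p \lhd_i y$ if and only if $P_i(y) \in F(p)$.
\item If $p \lhd_i q$ then $p|X \lhd_i q|Y$.
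\item $F(p) \cup \{ X \} \subseteq F(p|X)$. If $p$ is coherent or narrow, then so is $p|X$.
\item If the root of $q$ is short and $p \lhd_i q_\xi$ for all children $q_\xi$, then $p \lhd_i q$.
\item If the root of $q$ is short and all its children are narrow, then $q$ is narrow.
\end{enumerate}
\end{lemma}

\begin{proof}
Items (1) and (2) are direct inductions. For (3), the plans $p$ and $p|X$ have the same trims, which gives the inclusion and hence the preservation of narrowness. Coherence is preserved by (2).

We prove (4) by induction on $p$. The clause of Definition \ref{belowdef} about the children of $q$ holds by hypothesis. Suppose that $p$ is non-trivial. For each $\xi$ we have $p_\eta \lhd_i q_\xi$ for almost all $\eta$. Since $q$ has fewer than $\kappa$ children, almost all $\eta$ work for every $\xi$ at once. By induction $p_\eta \lhd_i q$ for these $\eta$.

For (5), two sets are $q$-equivalent exactly when they are $q_\xi$-equivalent for every $\xi$. Now use the inaccessibility of $\kappa$.
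\end{proof}

The leaves of a plan are well-ordered lexicographically. We give a pair of distinct leaves $u, v$ the {\em formal colour} $\col(u \wedge v)$, where $u \wedge v$ is their longest common initial segment. Copies of patterns in a plan are always taken with respect to this ordering and colouring.

\begin{definition}
A plan is {\em $\tau$-large} if every trim contains a copy of $\tau$ consisting of labelled leaves.
\end{definition}

\begin{lemma} \label{large}
Let $p$ be a plan and $\tau$ a pattern.
\begin{enumerate}
\item If $X$ and $Y$ are $p$-equivalent and $p|X$ is $\tau$-large, then $p|Y$ is $\tau$-large.
\item If $\tau$ is indecomposable, $p$ is $\tau$-large and $\bigcup_{i < k} X_i \in F(p)$, then $p|X_i$ is $\tau$-large for some $i < k$.
\item Let $\theta, \tau, i, \gamma, \mu, \gamma'$ be as in Lemma \ref{reduce}. If $p$ is $\tau(i, \gamma')$-large and $d : P \rightarrow \mu$, then $p|d^{-1}[a]$ is $\tau(i, \gamma)$-large for some $a \in P_\theta(\mu)$.
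\end{enumerate}
\end{lemma}

\begin{proof}
For (1), intersect a given trim with a trim that has no labels in $X \triangle Y$.

If (2) fails, choose for each $i$ a trim which contains no copy of $\tau$ labelled from $X_i$. Intersect these with a trim whose labels all lie in $\bigcup_{i < k} X_i$. The result is a trim, so it contains a labelled copy of $\tau$. This copy contains a copy labelled from a single $X_i$, which is a contradiction.

If (3) fails, choose for each $a \in P_\theta(\mu)$ a trim which contains no copy of $\tau(i, \gamma)$ labelled from $d^{-1}[a]$. There are fewer than $\kappa$ of these trims, so their intersection is a trim and contains a labelled copy of $\tau(i, \gamma')$. Applying Lemma \ref{reduce} to the composition of $d$ with the labelling gives a contradiction.
\end{proof}

\section{Realising a plan} \label{realisesection}

In a coherent plan the formal colours need not agree with the colours that $c$ assigns to the labels, even on a trim. We now find a thinner subtree on which they do agree.

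\begin{lemma} \label{realise}
If there is a coherent $\tau(i, \alpha)$-large plan, then $P$ has a chain of order type $\alpha$ which is homogeneous for $c$ with colour $i$.
\end{lemma}

\begin{proof}
Let $p$ be such a plan. By an {\em $i$-set} we mean a set of labelled leaves in which every pair has formal colour $i$. For each node $u$, let $s(u)$ be the least $\gamma$ such that some trim of $p_u$ contains no $i$-set of order type $\gamma$. Since $p$ has at most $\kappa$ nodes, $s(u) < \kappa^+$. By hypothesis $s(\langle \rangle) > \alpha$.

For a long node $u$, let $\bar s(u) < \kappa^+$ be least such that $s(v) \le \bar s(u)$ for almost all successors $v$ of $u$. Since $G_u$ is an ultrafilter, for every $\beta < \bar s(u)$ almost all successors $v$ satisfy $s(v) > \beta$.

Call a non-empty subtree $R$ of $p$ {\em good} if:
\begin{enumerate}
\item[(a)] Whenever $u, v \in R$ are incomparable and $u$ is lexicographically before $v$, we have $p_u \lhd_{\col(u \wedge v)} p_v$.
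\item[(b)] Whenever $u \in R$ is long and $v \in R$ properly extends $u$, we have $p_v \lhd_{\col(u)} p_u$.
\item[(c)] Each short node in $R$ has either all or none of its successors in $R$.
\end{enumerate}
The root by itself is good, and the union of an increasing chain of good subtrees is good.

\begin{claim} \label{extend}
Let $R$ be small and good, and let $u \in R$.
\begin{itemize}
\item If $u$ is short, then adding all successors of $u$ to $R$ gives a good subtree.
\item If $u$ is long, then $R \cup \{ w \}$ is good for almost all successors $w$ of $u$.
\end{itemize}
\end{claim}

\begin{proof}
Suppose that $v \in R$ is incomparable with $u$. By (a) and Definition \ref{belowdef}, almost all successors $w$ of $u$ satisfy the instance of (a) for $w$ and $v$. Suppose next that $u'$ is a long node which $u$ properly extends. By (b) we have $p_u \lhd_{\col(u')} p_{u'}$, so almost all successors $w$ of $u$ satisfy $p_w \lhd_{\col(u')} p_{u'}$. Since $R$ is small, almost all $w$ satisfy all these requirements.

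If $u$ is short, we may assume by (c) that $R$ contains no proper extension of $u$. All successors meet the requirements above, and the remaining instances of (a), between two successors of $u$, hold by coherence.

Let $u$ be long. Coherence gives the instance of (b) for $u$ and $w$. It remains to consider (a) for $w$ and a node $v \in R$ which properly extends $u$. By (b) we have $p_v \lhd_{\col(u)} p_u$, so $p_v \lhd_{\col(u)} p_w$ for almost all $w$. As $G_u$ is non-principal and $\kappa$-complete, almost all $w$ are also incomparable with $v$ and lexicographically after it, and then $v \wedge w = u$. Again there are fewer than $\kappa$ nodes $v$ to consider.
\end{proof}

We build a continuous increasing $\kappa$-sequence of small good subtrees, starting with the root. There are two kinds of task:
\begin{itemize}
\item For a short node $u$, add all successors of $u$.
\item For a long node $u$ and $\beta < \bar s(u)$, add a new successor $w$ of $u$ with $s(w) > \beta$.
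\end{itemize}
There are at most $\kappa$ tasks. We schedule each of them at $\kappa$ many stages, and carry it out by Claim \ref{extend} if the node $u$ is already present. Let $R$ be the union of the sequence. Then $R$ is good and contains all successors of its short nodes. If $u \in R$ is long and $\beta < \bar s(u)$, then $R$ contains $\kappa$ many successors $w$ of $u$ with $s(w) > \beta$.

\begin{claim} \label{keeptype}
If $u \in R$ and $\gamma < s(u)$, then $R$ contains an $i$-set of order type $\gamma$ consisting of leaves of $p_u$.
\end{claim}

\begin{proof}
We use induction on $p_u$. The claim is clear when $u$ is a leaf. Otherwise we form a trim of $p_u$ as follows. If $u$ is short we keep all its successors, and if $u$ is long we keep the successors $v$ with $s(v) \le \bar s(u)$. Above each retained successor $v$ we use a trim of $p_v$ with no $i$-set of type $s(v)$.

Since $\gamma < s(u)$, this trim contains an $i$-set $H$ of type $\gamma$. Let $H_v$ be the part of $H$ in $p_v$, so that $\ot(H_v) < s(v)$. There is an order preserving map $v \mapsto v'$ from the retained successors to successors of $u$ in $R$, such that $\ot(H_v) < s(v')$. If $u$ is short we take the identity. If $u$ is long we define the map by recursion, using that $\ot(H_v) < \bar s(u)$ and that each $v$ has fewer than $\kappa$ predecessors.

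By induction $R$ contains an $i$-set of type $\ot(H_v)$ in $p_{v'}$ for each $v$. The union of these sets has type $\gamma$. If two of them are non-empty then $\col(u) = i$, because $H$ is an $i$-set. So the union is an $i$-set.
\end{proof}

By Claim \ref{keeptype}, $R$ contains an $i$-set of order type $\alpha$. By (a), its labels form an increasing chain in $P$ on whose pairs $c$ has the constant value $i$. This proves Lemma \ref{realise}.
\end{proof}

\section{Reflection analysis} \label{reflectionsection}

In this section we assume that $P \rightarrow (\kappa)^1_\kappa$, and we fix a non-zero ordinal $\alpha < \kappa^+$ and a sufficiently large regular cardinal $\chi$.

We first find a point of $P$ which reflects to a model. The proof is a ramification argument in the manner of \cite{Todorcevic, Brodsky}. When $P = \kappa^+$ one can simply take $\delta = N \cap \kappa^+$ for a suitably closed $N$.

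\begin{lemma} \label{model}
There are $N \prec H(\chi)$ and $\delta \in P$ such that:
\begin{enumerate}
\item $|N| = \kappa$, $\kappa \subseteq N$, ${}^{<\kappa} N \subseteq N$, and $\kappa, P, c, \alpha \in N$.
\item If $B \in N$ and $\delta \in B \subseteq P$, then there is $b \in B \cap N$ with $b < \delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By recursion on length, choose a small $M_s \prec H(\chi)$ for each $s \in {}^{<\kappa} P$. We require that $M_s$ contains $\kappa, P, c, \alpha$, all entries of $s$ and all ordinals less than the length of $s$. We also require that $M_t \cup \mathcal{P}(M_t) \subseteq M_s$ for each proper initial segment $t$ of $s$. Fix an enumeration of each $M_s$ by an ordinal less than $\kappa$. The {\em type of $x$ over $s$} is the set of indices of those members of $M_s$ which contain $x$. Fix also a well-ordering $\sqsubset$ of $P$.

For $x \in P$ we define a sequence $s^x$ of length at most $\kappa$. Given $s^x \restriction \eta$ with $\eta < \kappa$, call $b$ a {\em candidate} if $b < x$ and $b$ has the same type as $x$ over $s^x \restriction \eta$. Let $s^x(\eta)$ be the $\sqsubset$-least candidate, and stop if there is none.

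If some $s^x$ has length $\kappa$, then $\delta = x$ and $N = \bigcup_{\eta < \kappa} M_{s^x \restriction \eta}$ are as required. So suppose that every $s^x$ has length less than $\kappa$. Colour $x$ by the length $\xi$ of $s^x$, together with the sequence of the types of $x$ over $s^x \restriction \eta$ for $\eta \le \xi$. The colours lie in $V_\kappa$, so there is an increasing chain $\langle x_\zeta : \zeta < \kappa \rangle$ of points with the same colour. Let $\xi$ be the common length of their sequences.

We show by induction on $\eta \le \xi$ that $s^{x_\zeta} \restriction \eta$ is eventually constant as a function of $\zeta$. Limit stages follow from the regularity of $\kappa$. Suppose that $s^{x_\zeta} \restriction \eta = s$ for all large $\zeta$, where $\eta < \xi$. These $x_\zeta$ all have the same type over $s$, so their sets of candidates at stage $\eta$ increase with $\zeta$. The least candidate is therefore $\sqsubset$-non-increasing, and so is eventually constant.

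Hence there are $\zeta < \zeta'$ with $s^{x_\zeta} = s^{x_{\zeta'}}$. But then $x_\zeta$ is a candidate for $x_{\zeta'}$ at stage $\xi$, a contradiction.
\end{proof}

Fix $N$ and $\delta$ as in Lemma \ref{model}. From now on all patterns have lengths at most $\alpha$. We will use the following consequences of (1) without comment:
\begin{itemize}
\item $N$ contains every element of $V_\kappa$ and every pattern.
\item If a plan is in $N$, then so are all its children.
\item If $p \in N$ is narrow, then every subset of $P$ is $p$-equivalent to a set in $N$.
\end{itemize}
Let
\[
\mathcal D = \{ (q, l) : q \in N \mbox{ is a plan, } l < k \mbox{ and } q \lhd_l \delta \}.
\]
The set $\mathcal D$ need not be in $N$, but all its small subsets are.

\begin{definition}
Let $\tau$ be a pattern.
\begin{itemize}
\item For $D \subseteq \mathcal D$, a {\em $(\tau, D)$-plan} is a coherent, narrow, $\tau$-large plan $p$ such that $q \lhd_l p$ for all $(q, l) \in D$.
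\item $\tau$ is {\em available} if for every small $D \subseteq \mathcal D$ there is a $(\tau, D)$-plan $p$ with $\{ x : x \le \delta \} \in F(p)$.
\item $\tau$ is {\em $i$-anchored} if for every small $D \subseteq \mathcal D$ there is a $(\tau, D)$-plan $p \in N$ with $p \lhd_i \delta$.
\end{itemize}
\end{definition}

The trivial plan $\delta$ shows that the empty pattern is available. The next lemma is the reason for requiring plans to be narrow.

\begin{lemma} \label{anchor}
If $\tau$ is indecomposable and available, then $\tau$ is $i$-anchored for some $i < k$.
\end{lemma}

\begin{proof}
Suppose not. For each $i < k$ choose a small $D_i \subseteq \mathcal D$ witnessing that $\tau$ is not $i$-anchored, and let $D = \bigcup_{i < k} D_i$. Let $B$ be the set of $b \in P$ for which there is a $(\tau, D)$-plan $p$ with $\{ x : x \le b \} \in F(p)$. Then $B \in N$ and $\delta \in B$, so there is $b \in B \cap N$ with $b < \delta$. By elementarity there is a witness $p \in N$ for $b$.

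Now $\bigcup_{i < k} P_i(\delta) = \{ x : x < \delta \} \in F(p)$. By Lemma \ref{large}(2), $p|P_i(\delta)$ is $\tau$-large for some $i$. Choose $X \in N$ which is $p$-equivalent to $P_i(\delta)$. By Lemmas \ref{basic} and \ref{large}(1), $p|X$ is a $(\tau, D)$-plan, and it lies in $N$. The filter $F(p|X)$ contains $X$ and extends $F(p)$, so it contains $P_i(\delta)$. Thus $p|X \lhd_i \delta$, contrary to the choice of $D_i$.
\end{proof}

\begin{lemma} \label{shortsum}
Let $\gamma = \sum_{\xi < \epsilon} \gamma_\xi \le \alpha$, where $0 < \epsilon < \kappa$. If every $\tau(i, \gamma_\xi)$ is $i$-anchored, then $\tau(i, \gamma)$ is $i$-anchored.
\end{lemma}

\begin{proof}
Let $D \subseteq \mathcal D$ be small. By recursion on $\xi < \epsilon$, let
\[
D_\xi = D \cup \{ (p_\eta, i) : \eta < \xi \},
\]
and choose a $(\tau(i, \gamma_\xi), D_\xi)$-plan $p_\xi \in N$ with $p_\xi \lhd_i \delta$. These choices ensure that each $D_\xi$ is a small subset of $\mathcal D$.

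Let $p$ be the plan with children $p_\xi$ and a short root of colour $i$. Then $p \in N$, $p$ is coherent, and $p \lhd_i \delta$. By Lemma \ref{basic}, $p$ is narrow and $q \lhd_l p$ for all $(q, l) \in D$. A trim of $p$ includes a trim of each $p_\xi$, and so contains a labelled copy of $\tau(i, \gamma_\xi)$ in each $p_\xi$. The union of these is a copy of $\tau(i, \gamma)$.
\end{proof}

We come to the central step, where $\kappa$ many plans are glued into one narrow plan.

\begin{lemma} \label{longsum}
Let $\rho \le \alpha$ have cofinality $\kappa$. If $\tau(i, \gamma)$ is $i$-anchored whenever $0 < \gamma < \rho$, then $\tau(i, \rho)$ is available.
\end{lemma}

\begin{proof}
By Lemma \ref{kunen}, fix a strongly compact $\theta < \kappa$ such that $\rho$ and all the lengths of $\tau$ are $\theta$-stable.

Let $\mathcal Y$ be the set of pairs $(r, h) \in N$ such that $r$ is a coherent plan, $r \lhd_i \delta$, and $h : P \rightarrow \theta$. Say that $(r, h)$ {\em describes} a set $X \subseteq P$ if $X$ is $r$-equivalent to $h^{-1}[t]$ for some $t \subseteq \theta$.

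\begin{claim} \label{describe}
Let $\mathcal X$ be a small family of subsets of $P$, let $D \subseteq \mathcal D$ be small, and let $0 < \gamma < \rho$. Then there is $(r, h) \in \mathcal Y$ which describes every member of $\mathcal X$, and is such that $r$ is a $(\tau(i, \gamma), D)$-plan.
\end{claim}

\begin{proof}
Enumerate $\mathcal X$ as $\langle X_\zeta : \zeta < \epsilon \rangle$ with $\epsilon < \kappa$. Let $\mu = 2^{|\epsilon|}$, and let $\gamma' < \rho$ be given by Lemma \ref{reduce} for $\gamma$ and $\mu$. Since $\tau(i, \gamma')$ is $i$-anchored, there is a $(\tau(i, \gamma'), D)$-plan $p \in N$ with $p \lhd_i \delta$.

For each $\zeta$ choose $X'_\zeta \in N$ which is $p$-equivalent to $X_\zeta$. The sequence of these sets is in $N$. Hence so is the function $d : P \rightarrow \mathcal{P}(\epsilon)$ given by
\[
d(x) = \{ \zeta < \epsilon : x \in X'_\zeta \}.
\]
By Lemma \ref{large}(3) there is $a \subseteq \mathcal{P}(\epsilon)$ with $|a| < \theta$ such that $r = p|d^{-1}[a]$ is $\tau(i, \gamma)$-large. Choose $e : \mathcal{P}(\epsilon) \rightarrow \theta$ which is injective on $a$, and let $h = e \circ d$. Since $a, e \in V_\kappa$, we have $(r, h) \in N$.

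By Lemma \ref{basic}, $r$ is a $(\tau(i, \gamma), D)$-plan and $r \lhd_i \delta$. On the set $d^{-1}[a]$, which is in $F(r)$, the value of $h$ determines membership in each $X'_\zeta$. So $(r, h)$ describes $X'_\zeta$. Since $F(p) \subseteq F(r)$, it also describes $X_\zeta$.
\end{proof}

The set $\mathcal Y$ is non-empty and has size at most $\kappa$. Let $\langle (r_\xi, h_\xi) : \xi < \kappa \rangle$ list each of its members $\kappa$ times. Consider the following subsets of $\kappa$:
\begin{enumerate}
\item[(i)] $\{ \xi : (r_\xi, h_\xi) \mbox{ describes } X \}$, for each $X \subseteq P$.
\item[(ii)] $\{ \xi : q \lhd_l r_\xi \}$, for each $(q, l) \in \mathcal D$.
\item[(iii)] $\{ \xi : r_\xi \mbox{ is $\tau(i, \gamma)$-large} \}$, for each non-zero $\gamma < \rho$.
\end{enumerate}
Since $\cf(\rho) = \kappa$, Claim \ref{describe} shows that any small family of these sets has an intersection of size $\kappa$. By Lemma \ref{menas} there is a non-principal $\kappa$-complete ultrafilter $G$ on $\kappa$ which contains all of them.

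Let $p$ be the plan with children $r_\xi$ for $\xi < \kappa$, whose root is long, has colour $i$ and carries $G$. We check that $p$ is a $(\tau(i, \rho), \mathcal D)$-plan.

\begin{claim}
$p$ is narrow.
\end{claim}

\begin{proof}
Let $X \subseteq P$. By (i), the $\kappa$-completeness of $G$ and the fact that $2^\theta < \kappa$, there is a single set $t(X) \subseteq \theta$ such that $X$ is $r_\xi$-equivalent to $h_\xi^{-1}[t(X)]$ for almost all $\xi$. If $t(X) = t(Y)$, then $X$ and $Y$ are $r_\xi$-equivalent for almost all $\xi$, and hence are $p$-equivalent. So there are at most $2^\theta$ classes.
\end{proof}

\begin{claim}
$q \lhd_l p$ for every $(q, l) \in \mathcal D$, and $p$ is coherent.
\end{claim}

\begin{proof}
We prove the first assertion by induction on $q$. By (ii), $q \lhd_l r_\xi$ for almost all $\xi$. If $q$ is non-trivial, then $q_\eta \lhd_l \delta$ for almost all $\eta$. For these $\eta$ we have $(q_\eta, l) \in \mathcal D$, so $q_\eta \lhd_l p$ by induction. Both clauses of Definition \ref{belowdef} are therefore satisfied.

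For every $\xi$ we have $(r_\xi, i) \in \mathcal D$, and so $r_\xi \lhd_i p$. Since the children of $p$ are coherent, $p$ is coherent.
\end{proof}

\begin{claim}
$p$ is $\tau(i, \rho)$-large.
\end{claim}

\begin{proof}
Let $T$ be a trim of $p$, and let $\langle \gamma_\eta : \eta < \kappa \rangle$ be a sequence of non-zero ordinals which is cofinal in $\rho$. By (iii) we may choose an increasing sequence $\langle \xi_\eta : \eta < \kappa \rangle$ such that $\langle \xi_\eta \rangle \in T$ and $r_{\xi_\eta}$ is $\tau(i, \gamma_\eta)$-large. Then $T$ contains a labelled copy of $\tau(i, \gamma_\eta)$ in each $r_{\xi_\eta}$. The union of these is a copy of $\tau(i, \sum_{\eta < \kappa} \gamma_\eta)$, and $\sum_{\eta < \kappa} \gamma_\eta \ge \rho$.
\end{proof}

Finally $P_i(\delta) \in F(r_\xi)$ for every $\xi$, so $\{ x : x \le \delta \} \in F(p)$. Thus $p$ witnesses the availability of $\tau(i, \rho)$ for all small $D \subseteq \mathcal D$ at once, and Lemma \ref{longsum} is proved.
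\end{proof}

\section{The main theorem} \label{mainsection}

\begin{theorem} \label{mainthm}
Let $\kappa$ be a measurable limit of strongly compact cardinals, and let $P$ be a partial order. Then the following are equivalent:
\begin{enumerate}
\item $P \rightarrow (\kappa)^1_\kappa$.
\item $P \rightarrow (\alpha)^2_k$ for all $\alpha < \kappa^+$ and $k < \omega$.
\item $P \rightarrow (\kappa + 1)^2_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (2) implies (3). That (3) implies (1) is well known. Given $f : P \rightarrow \kappa$, colour a pair $x < y$ according to whether $f(x) < f(y)$. The function $f$ can not be strictly increasing on a chain of type $\kappa + 1$. So it is non-increasing on some chain of type $\kappa$, and is constant on a final segment of that chain.

Assume (1). Let $0 < \alpha < \kappa^+$, let $c$ colour the pairs $x < y$ from $P$ with $k$ colours, and suppose for a contradiction that there is no homogeneous chain of type $\alpha$. We use the notation of Section \ref{reflectionsection}. By Lemma \ref{realise}, no pattern of the form $\tau(i, \alpha)$ is $i$-anchored.

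We define patterns $\tau_n$ and colours $i_n$ for $n < \omega$, in such a way that each $\tau_n$ is indecomposable and available. Let $\tau_0$ be empty. Given $\tau_n$, use Lemma \ref{anchor} to choose $i_n$ such that $\tau_n$ is $i_n$-anchored. Let $\rho_n \le \alpha$ be the least non-zero ordinal such that $\tau_n(i_n, \rho_n)$ is not $i_n$-anchored, and let $\tau_{n+1} = \tau_n(i_n, \rho_n)$.

Since $\tau_n$ is $i_n$-anchored, $\rho_n > 1$. By Lemma \ref{shortsum}, $\rho_n$ is not a sum of fewer than $\kappa$ smaller ordinals. As $\rho_n < \kappa^+$, it follows that $\rho_n$ is indecomposable and has cofinality $\kappa$. By Lemma \ref{longsum} the pattern $\tau_{n+1}$ is available, so the construction continues.

There are only $k$ colours, so $i_m = i_n$ for some $m < n$. Every copy of $\tau_n$ contains a copy of $\tau_{m+1}$, so every $\tau_n$-large plan is $\tau_{m+1}$-large. Since $\tau_n$ is $i_n$-anchored, $\tau_{m+1}$ is $i_m$-anchored. This contradicts the choice of $\rho_m$.
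\end{proof}

\begin{theorem} \label{mainthm2}
If $\kappa$ is a measurable limit of strongly compact cardinals, then $\kappa^+ \rightarrow (\alpha)^2_k$ for all $\alpha < \kappa^+$ and $k < \omega$.
\end{theorem}

\begin{proof}
Every function from $\kappa^+$ to $\kappa$ is constant on a set of size $\kappa^+$, so Theorem \ref{mainthm} applies with $P = \kappa^+$.
\end{proof}

\begin{remark}
By the examples of Sierpi\'nski and of Milner and Rado mentioned in the introduction, neither the bound on $\alpha$ nor the bound on $k$ in Theorem \ref{mainthm2} can be raised.

Beyond the inaccessibility of $\kappa$, the hypothesis was used in two places: to extend one filter on $\kappa$ in Lemma \ref{longsum}, and to reduce partitions in Lemma \ref{reduce}. We do not know whether $(*)$ holds for every measurable cardinal, or even for the least supercompact cardinal.
\end{remark}

\end{document}
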